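# Linear inviscid damping for monotone stratified shear flows in a channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Miles–Howard condition implies linear inviscid damping, modulo neutral waves, for every smooth strictly monotone Boussinesq shear flow in a periodic channel. At any positive Richardson number, the corresponding result holds under a spectral condition, which we verify for stratified Couette flow. No boundary or orthogonality condition is imposed on the data, and the main rates and the Sobolev exponents are optimal. For Couette flow we determine exactly which hypotheses of the theorem of Coti Zelati and Nualart are needed. In particular, their endpoint condition must be imposed precisely when $2/9<\beta^2\le 1/4$.

## 1. Introduction

Let $U,N^2\in C^\infty[0,1]$ with $U'>0$ and $N^2>0$. On $\mathbb T\times[0,1]$ consider the linearized Euler–Boussinesq system
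$$(\partial_t+U\partial_x)\omega=U''\partial_x\psi-N^2\partial_x\rho,\qquad(\partial_t+U\partial_x)\rho=\partial_x\psi,\qquad\Delta\psi=\omega,\qquad\psi|_{y=0,1}=0 .$$
The velocity is $v=\nabla^\perp\psi$, and $\rho$ is the density perturbation divided by $-\bar\rho'$. Stratified Couette flow is $U=y$, $N=\beta$. The data $u^0=(\omega^0,\rho^0)$ have zero $x$-mean, and we write
$$|u^0|_s=\|\omega^0\|_{H^{s-1}}+\|\rho^0\|_{H^s}.$$

Let $J=N^2/U'^2$ be the Richardson number and $\gamma=\sqrt{1/4-J}\in[0,\frac12)\cup i(0,\infty)$. For $t\ge1$ put
$$\Lambda_y(t)=\frac{t^{\operatorname{Re}\gamma(y)}}{|\gamma(y)|+1/\log(et)} .$$
Let $\Lambda$ and $\mu$ be $\Lambda_y$ and $\operatorname{Re}\gamma(y)$ at a minimum point of $J$. Thus $\Lambda(t)$ is comparable to $1$, $\log(et)$ or $t^\mu$ according as $\min J$ is above, equal to, or below $1/4$.

### Previous results

**Coti Zelati and Nualart [1]** treat Couette flow in the channel. They prove
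$$\|v^x\|_{L^2}+\|\rho\|_{L^2}\lesssim t^{-1/2}\Lambda(t),\qquad\|v^y\|_{L^2}\lesssim t^{-3/2}\Lambda(t)\tag{1.1}$$
for data in $H^3_y\times H^3_y$ and $H^4_y\times H^4_y$ respectively. The data must vanish on the walls, have no component along the eigenfunctions, and satisfy an orthogonality condition (H) at the ends of the essential spectrum.

**Enciso and Nualart [2]** obtain rates depending on $J(y)$ for a class of monotone flows. There $N^2$, $U''$ and the data are supported away from the walls, and the profile satisfies smallness and sign conditions. That class is disjoint from ours. It contains neither the flow of [1] nor any flow with $J>1/4$ throughout.

**Without walls**, Yang and Lin [3] proved (1.1) for Couette flow with minimal regularity. Flows near Couette are treated in [4], and the nonlinear problem in [5]. Laplace-transform asymptotics for Couette flow go back to [8, 9].

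To my knowledge, no damping theorem was available for general flows satisfying the Miles–Howard condition, or for general data in the setting of [1].

### New results

For $k\ge1$ the Taylor–Goldstein equation is
$$\phi''=\Big(k^2+\frac{U''}{U-c}-\frac{N^2}{(U-c)^2}\Big)\phi .$$
For a wall $b\in\{0,1\}$, let $\phi_{k,b}\ne0$ be the solution with $c=U(b)$ that vanishes on the opposite wall. **Condition (S)** requires the following for every $k\ge1$.

* **(S1)** No nonzero solution with $c\notin\mathbb R$ vanishes on both walls.
* **(S2)** The same holds for the limiting solutions at $c+i0$, where $U(0)<c<U(1)$. These are defined after Lemma 1.
* **(S3)** If $J(b)\le1/4$, then $\phi_{k,b}(y)$ is not $o\big(|y-b|^{1/2}\Lambda_b(1/|y-b|)\big)$ as $y\to b$.

No uniformity in $k$ is assumed.

**Theorem A.** *Condition (S) holds if $J>1/4$ on $[0,1]$. It also holds for Couette flow with any $\beta>0$. If $\beta^2\le1/4$, Couette flow has no eigenvalue $c\in\mathbb C\setminus[0,1]$.*

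Let $c_{k,n}$ be the eigenvalues outside the range of $U$, with Riesz projections $\Pi_{k,n}$. Define the wave part and the damped part of the solution by
$$u^{\rm w}=\sum_{k\ne0}\sum_ne^{ik(x-c_{k,n}t)}\Pi_{k,n}u^0_k,\qquad u^{\rm d}=u-u^{\rm w}.$$
If $|u^0|_2<\infty$ and $\rho^0=0$ on the wall $b$, consider the condition
$$\int_0^1\phi_{k,b}\Big(\frac{\omega^0_k}{U-U(b)}-\frac{N^2\rho^0_k}{(U-U(b))^2}\Big)dy=0\quad\text{for all }k\ge 1.\tag{H$_b$}$$
In the setting of [1], two integrations by parts identify $(\mathrm H_0)$ and $(\mathrm H_1)$ with (H). Define
$$E_b(t)=\begin{cases}t^{-1/2}\Lambda_b(t)^{-1}&\text{if }\rho^0\not\equiv0\text{ on the wall }b,\\ t^{-1}\Lambda_b(t)^{-2}&\text{if }\rho^0=0\text{ there but }(\mathrm H_b)\text{ fails},\\0&\text{otherwise.}\end{cases}$$

**Theorem B.** *Assume (S), and let $|u^0|_1<\infty$ and $t\ge1$.*

1. *The $c_{k,n}$ are real and simple. For each $k$ they accumulate at $U(b)$ if and only if $J(b)>1/4$. The series for $(v^{\rm w},\rho^{\rm w})$ converges in $L^2$, uniformly in $t$.*
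2. *Let $\varepsilon=0$ if $\rho^0$ vanishes on both walls, and $\varepsilon=1$ otherwise. Then*
$$\|\partial_x(v^{\rm d},\rho^{\rm d})(t)\|_{L^2}\lesssim t^{-1/2}\big(\Lambda(t)+\varepsilon\sqrt{\log(et)}\big)\,|u^0|_1 .$$
3. *For $|u^0|_2<\infty$,*
$$\|\partial_x^2v^{y,\rm d}(t)\|_{L^2}\lesssim\big(t^{-3/2}\Lambda(t)+E_0(t)+E_1(t)\big)\,|u^0|_2 .$$
4. *If $\rho^0$ vanishes on both walls, then $|(v^{\rm d},\rho^{\rm d})(t,x,y)|\lesssim t^{-1/2}\Lambda_y(t)\,|u^0|_2$ at every point.*
5. *If $J(b)>1/4$ and $u^{\rm w}=0$, then $\rho^0=0$ on the wall $b$. If moreover $|u^0|_2<\infty$, then $(\mathrm H_b)$ holds.*
6. *If $|u^0|_2<\infty$, $J(b)\le1/4$ and $t^{-3/2}\Lambda(t)=o(E_b(t))$, then $\limsup_{t\to\infty}\|v^{y,\rm d}(t)\|_{L^2}/E_b(t)>0$.*

The estimates hold mode by mode. Without the factors $\partial_x$, parts 2 and 3 therefore need only data in $L^2_x(L^2_y\times H^1_y)$ and $L^2_x(H^1_y\times H^2_y)$. Proposition 6 shows that these exponents, and the rates $t^{-1/2}\Lambda$ and $t^{-3/2}\Lambda$, are optimal for estimates uniform in $k$.

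**Corollary C.** *Let $J>1/4$ on $[0,1]$. Every solution with $|u^0|_1<\infty$ has $(v^{\rm d},\rho^{\rm d})\to0$ in $L^2$. If $u^{\rm w}=0$, then*
$$\|(v,\rho)(t)\|_{L^2}\lesssim t^{-1/2}|u^0|_1,\qquad\|v^y(t)\|_{L^2}\lesssim t^{-3/2}|u^0|_2 .$$

**Corollary D.** *For Couette flow, the following conditions are necessary and sufficient for (1.1).*

| | first estimate ($\lvert u^0\rvert_1<\infty$) | second estimate ($\lvert u^0\rvert_2<\infty$) |
|---|---|---|
| $\beta^2>1/4$ | $u^{\rm w}=0$ | $u^{\rm w}=0$ |
| $2/9<\beta^2\le1/4$ | none | $\rho^0=0$ on the walls, $(\mathrm H_0)$, $(\mathrm H_1)$ |
| $0<\beta^2\le2/9$ | none | $\rho^0=0$ on the walls |

Both corollaries follow from Theorems A and B. For the first row, note that a nonzero almost periodic function does not tend to zero. For the other rows, note that $t^{-1-2\mu}\lesssim t^{-3/2+\mu}$ exactly when $\mu\ge1/6$, that is, when $\beta^2\le2/9$.

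**Method and credit.** We estimate the resolvent on a contour at distance about $1/t$ from the essential spectrum, passing between the eigenvalues. Near each endpoint, the effect of the wall on the Green's function is a rank-one term. We use Howard's substitution [7] and the regularization of the source term from [1]. The first assertion of Theorem A is essentially due to Miles and Howard [6, 7]. The absence of unstable Couette modes is left open in [1], but the statement goes back to the classical literature, see [8]. We give a short proof. The main new results are Theorem B and its corollaries.

## 2. Reduction to one mode

After a Galilean shift and a change of time scale, $U(0)=0$ and $U'\ge1$. By conjugation it suffices to take $k\ge1$. Replace $(y,U,\psi_k,\omega_k,\rho_k)$ by $(ky,kU,k^2\psi_k,\omega_k,k\rho_k)$. This leaves $J$ unchanged and gives, on $[0,k]$,
$$\partial_tu+i\mathcal Lu=0,\qquad\mathcal L(\omega,\rho)=(U\omega-U''\psi+N^2\rho,\;U\rho-\psi),\qquad\psi''-\psi=\omega .$$
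The walls are now $b\in\{0,k\}$, and $U$ has range $[0,V]$ with $V\ge1$. The functions $U'$, $N^{\pm2}$ and all their derivatives are bounded uniformly in $k$. **Constants below are independent of $k$** unless $k$ is declared fixed.

Write $\|u\|_s=\|\omega\|_{H^{s-1}}+\|\rho\|_{H^s}$ and $\|u\|_E=\|\psi\|_{H^1}+\|\rho\|_{L^2}$. We shall prove
$$\sum_n\|\Pi_nu^0\|_E\lesssim\|u^0\|_1,\tag{2.1}$$
$$\|u^{\rm d}\|_E\lesssim t^{-1/2}\Lambda(t)\|u^0\|_1+t^{-1/2}\sqrt{\log(et)}\sum_b|\rho^0(b)|,\tag{2.2}$$
$$\|\psi^{\rm d}\|_{L^2}\lesssim t^{-3/2}\Lambda(t)\|u^0\|_2+\sum_b\Big(\frac{|\rho^0(b)|}{t^{1/2}\Lambda_b(t)}+\frac{|H_b|}{t\Lambda_b(t)^2}\Big),\tag{2.3}$$
$$|(\psi^{\rm d},\partial_y\psi^{\rm d},\rho^{\rm d})(t,y)|\lesssim t^{-1/2}\Lambda_y(t)\|u^0\|_2\quad\text{if }\rho^0(0)=\rho^0(k)=0.\tag{2.4}$$
Here $|H_b|\lesssim\|u^0\|_2$, and when $\rho^0(b)=0$ the number $H_b$ is a nonzero multiple of the integral in $(\mathrm H_b)$. Undoing the scaling and summing in $k$ gives the convergence and the estimates in parts 1–4 of Theorem B.

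Put $w=w_y=U(y)-c$. The Taylor–Goldstein equation becomes
$$\phi''=Q\phi,\qquad Q=1+U''/w-N^2/w^2 .\tag{2.5}$$
The resolvent problem is symmetric under conjugation and under $(y,U,c,\rho)\mapsto(k-y,V-U,V-c,-\rho)$. It therefore suffices to prove resolvent estimates for $\operatorname{Re}c\le V/2$.

**Weights.** Set $\Lambda_y(s)=\Lambda_y(1)$ for $s<1$. Since $\mu<1/2$, we can fix $\sigma$ and $\kappa$ with
$$2\mu<\sigma<\tfrac12+\mu,\qquad\tfrac12-\mu<\kappa<1-\sigma .$$
From the definition and $|\gamma(y)-\gamma(y')|\lesssim|y-y'|^{1/2}$ we get, for $s,s'\ge1$,
$$1\lesssim\Lambda_y\lesssim\Lambda,\qquad\Lambda_y(s)\le\Lambda_y(ss')\lesssim s'^{\sigma/2}\Lambda_y(s),\qquad\Lambda_y(s)\approx\Lambda_{y'}(s)\ \text{ if }|y-y'|\lesssim1/s.\tag{2.6}$$
Define
$$r_y=\min(1,|w_y|),\qquad m_y=r_y^{1/2}\Lambda_y(1/r_y),\qquad\mathfrak n(r)=\min(1,r)^{-1/2}\Lambda(1/r).$$
The function $\mathfrak n$ is nonincreasing and integrable at $0$. On $(0,1]$, the function $r\mathfrak n(r)$ is increasing up to a constant factor. Also $m_y\lesssim r_y\mathfrak n(r_y)\lesssim1$.

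Let $y_c$ be the point of $[0,k]$ where $|w|$ is least, and let $W(\phi_1,\phi_2)=\phi_1\phi_2'-\phi_1'\phi_2$.

## 3. Homogeneous solutions

**Lemma 1 (the critical layer).** *Fix $0<\delta<M$. Suppose that $\delta\le|w_s|\le M$, that $|w_y|\le M$, and that $w\ne0$ on the closed interval between $s$ and $y$. Let $\phi$ solve (2.5) with bounded Cauchy data at $s$ that do not depend on $c$. Then*
$$|\partial_c^j\partial_y^a\phi(y,c)|\lesssim_j m_y\,r_y^{-a-j}\qquad(j\ge0,\ a=0,1).$$

*Proof.* **The case $j=0$.** The function $g=w^{-1/2}\phi$ satisfies
$$(wg')'=\big(w+U''/2+U'^2\gamma^2/w\big)g.\tag{3.1}$$
Use $U$ as the independent variable and put $Z=(g,\,w\,dg/dU)$. Then $\phi=w^{1/2}Z_1$, $\phi'=U'w^{-1/2}(Z_1/2+Z_2)$, and
$$\frac{dZ}{dU}=\Big(\frac Aw+B\Big)Z,\qquad A=\begin{pmatrix}0&1\\\gamma^2&0\end{pmatrix}.$$
The matrix $B$ is affine in $c$. It is bounded with all its derivatives when $w$ is bounded.

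Let $A_c=A(y_c)$. Since $e^{\lambda A}=\cosh(\gamma\lambda)I+\gamma^{-1}\sinh(\gamma\lambda)A$, we have $|w^{\pm A_c}|\lesssim\Lambda_{y_c}(1/|w|)$. Also $|A-A_c|\lesssim|w|$. Hence $\tilde Z=w^{-A_c}Z$ solves
$$\frac{d\tilde Z}{dU}=\mathcal E_c\tilde Z,\qquad\mathcal E_c=w^{-A_c}\Big(\frac{A-A_c}w+B\Big)w^{A_c},\qquad|\mathcal E_c|\lesssim|w|^{-\sigma}.\tag{3.2}$$
As $\sigma<1$, the propagator of (3.2) and its inverse are bounded. Together with (2.6), this proves the case $j=0$.

**Derivatives.** Let $r=\frac14\min(|w_y|,|w_s|)\approx r_y$, and let $I$ be the interval with endpoints $U(y)$ and $U(s)$. If $\operatorname{dist}(c,I)\ge r$, apply Cauchy's estimate on a disc of radius $r/2$.

Otherwise $\operatorname{Re}c\in I$ is at distance at least $3r$ from both endpoints, and we may assume $0<\operatorname{Im}c<r$. Split the propagator of $Z$ at $U=\operatorname{Re}c\pm r$. The two outer factors are holomorphic on the disc of radius $r/2$ about $c$. On that disc the factor next to $s$ is $O(\Lambda_y(1/r))$ by (3.2), and the factor next to $y$ is $O(1)$ by Gronwall's inequality. It remains to show that the $j$th derivative of the middle factor is $O(r^{-j})$.

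After translation and scaling by $r$, the middle factor is the propagator $T(\zeta)$ from $x=-1$ to $x=1$ of a system
$$\frac{dZ}{dx}=\frac{C(x,\zeta)}{x-\zeta}Z .$$
Here $C$ is polynomial in $\zeta$ and has uniformly bounded derivatives. We must bound $T^{(j)}(i\eta)$ for $0<\eta\le1$.

For $\zeta=\xi+i\eta$ with $\xi$ small, substitute $x=x'+\xi(1-x'^2)$. The endpoints are fixed, and $x-\zeta=x'-\xi x'^2-i\eta$. At $\xi=0$, the new coefficient matrix and each of its $\xi$-derivatives are $O(1/(|x'|+\eta))$. Differentiating the Picard series gives
$$|T^{(j)}(i\eta)|\lesssim_j\eta^{-C_0}(1+|\log\eta|)^j\lesssim_j\eta^{-C_0-1},$$
with $C_0$ **independent of $j$**. Take an integer $n>C_0+2$. Since $T$ is holomorphic, Taylor's formula about $i$ gives
$$|T^{(j)}(i\eta)|\lesssim1+\int_\eta^1\tau^{n-1}|T^{(j+n)}(i\tau)|\,d\tau\lesssim1.\qquad\square$$

The bound in (3.2) is uniformly integrable. So the propagators of (3.2) converge whenever the coefficients $\mathcal E_c$ converge almost everywhere. Letting $\operatorname{Im}c\downarrow0$ defines the solutions at $c+i0$. For these, $\arg w\in\{0,-\pi\}$, and $\tilde Z$ is continuous across $w=0$.

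Fix $R\ge1$ such that $|Q-1|\le1/4$ whenever $|w|\ge R$. For a solution $\phi$, write $p=\phi+\phi'$, $q=\phi-\phi'$ and $Y_\phi=(\phi,\phi')$. Let $\phi_+$ and $\phi_-$ be nonzero solutions vanishing at $k$ and at $0$ respectively.

**Lemma 2 (the far field).** *Suppose $|w|\ge R$ on $(s,k]$. Then $|p_+|\le|q_+|$ on $[s,k]$. Let $\chi_s$ be the solution with $q(s)=0$ and $W(\chi_s,\phi_+)=1$. For $s\le y\le z\le k$,*
$$|q_+(z)|\le e^{-(z-y)/2}|q_+(y)|,\qquad|Y_{\chi_s}(y)|\,|Y_{\phi_+}(z)|\lesssim e^{-(z-y)/2}.$$

*Proof.* Put $\epsilon=(Q-1)/2$, so that $|\epsilon|\le1/8$. Then
$$(p/q)'=2p/q+\epsilon(1+p/q)^2,\qquad(q/p)'=-2q/p-\epsilon(1+q/p)^2 .$$
Thus $|p/q|\le1$ is preserved backward from $k$, and $|q/p|\le1/2$ is preserved forward from $s$. The first estimate follows from $q_+'/q_+=-1-\epsilon(1+p_+/q_+)$. The second follows from the first and
$$1=\tfrac12|q_{\chi_s}p_+-p_{\chi_s}q_+|\ge\tfrac14|p_{\chi_s}q_+|.\qquad\square$$

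**Normalization.** We use two zones for $c$.

* The *interior zone* is $\delta\le\operatorname{Re}c\le V-\delta$, $0<|\operatorname{Im}c|\le\varepsilon_0$. Here define $s_\pm$ by $U(s_+)=\min(V,\operatorname{Re}c+2R)$ and $U(s_-)=\max(0,\operatorname{Re}c-2R)$.
* The *wall zone* is $|c|\le2R$, $\operatorname{Re}c\le1/4$, $c\notin[0,\infty)$. Here define $s_+$ by $U(s_+)=\min(V,2R)$.

The points $s_\pm$ are held fixed when we differentiate in $c$. Normalize $q_+(s_+)=1$ and, in the interior zone, $p_-(s_-)=1$. Put $\chi=\chi_{s_+}$, so that $\chi(s_+)=\chi'(s_+)=-1$.

For $y\ge s_+$, Lemma 2 bounds $\phi_+$ on a $c$-disc of fixed radius, so Cauchy's estimate bounds its $c$-derivatives. The same holds for $\phi_-$ on $y\le s_-$. Combining this with Lemma 1 gives
$$|\partial_c^j\partial_y^a\phi(y)|\lesssim m_yr_y^{-a-j}e^{-|y-y_c|/2}\tag{3.3}$$
in each of the following cases:

* $\phi=\phi_+$ and $\operatorname{Re}w_y\ge-8R$;
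* $\phi=\phi_-$ and $\operatorname{Re}w_y\le8R$, in the interior zone;
* $\phi=\chi$ and $|\operatorname{Re}w_y|\le8R$.

For $\phi_+$ and $y>0$, (3.3) also holds at $c=0$.

**Lemma 3.** *Assume (S2). For each $\delta>0$ there is $\varepsilon_0>0$ such that $|W(\phi_-,\phi_+)|\gtrsim1$ in the interior zone.*

*Proof.* Otherwise $W\to0$ along a sequence $(k,c)$ with $\operatorname{Im}c\downarrow0$. The Cauchy data at $s_\pm$ have size $\approx1$, so we may assume they converge to nonzero limits. If $k$ is constant along a subsequence, the limit contradicts (S2).

So let $k\to\infty$, and translate $y_c$ to $0$. By symmetry we may assume that the right wall tends to $+\infty$. The left wall tends to some $y_-\in[-\infty,0)$. Along a subsequence, $U'$ and $N^2$ converge locally smoothly to positive constants.

By (3.2) and Lemma 2, the limit is a nonzero solution of $\phi''=(1-J/(y-i0)^2)\phi$ with constant $J>0$. It is bounded at $+\infty$. It vanishes at $y_-$ if $y_-$ is finite, and it is bounded at $-\infty$ otherwise.

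Boundedness at $+\infty$ makes it a multiple of $y^{1/2}K_\gamma(y)$. By [10, §§10.27, 10.34], for $x>0$,
$$K_\gamma(e^{-i\pi}x)=e^{i\pi\gamma}K_\gamma(x)+i\pi I_\gamma(x)=\cos(\pi\gamma)K_\gamma(x)+\tfrac{i\pi}2(I_\gamma+I_{-\gamma})(x).\tag{3.4}$$
Here $\cos\pi\gamma>0$. The real and imaginary parts are independent real solutions of the modified Bessel equation, one decaying and one exponentially growing. So (3.4) never vanishes and is unbounded, a contradiction. $\square$

In the wall zone put
$$D(c)=\phi_+(0,c),\qquad\theta(c)=-\chi(0,c)/D(c).$$
Let $\Omega=\{|c|\le\delta_0\}\setminus[0,\infty)$. On $\Omega$ we have $m_0=|c|^{1/2}\Lambda_0(1/|c|)$.

**Lemma 4 (the wall).** *Assume (S). For small $\delta_0$ the following hold.*

*(a) If $J(0)\le1/4$, then $|D|\approx m_0$ on $\Omega$. If $J(0)>1/4$, then $D$ has infinitely many zeros in $\Omega$. In that case, for each large $t$ there is $\tau$ with $1\le\tau\lesssim1$ such that $|D|\approx m_0$ on*
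$$\Omega\cap\partial\{\operatorname{Re}c\ge-\tau/t,\ |\operatorname{Im}c|\le1/t\}.$$

*(b) The negative eigenvalues $c_n$ are the zeros of $D$ in $(-R,0)$. There are $O(1)$ of them in each dyadic interval, and*
$$|D'(c_n)|\approx|c_n|^{-1/2},\qquad|\operatorname{Res}_{c_n}\theta|\approx|c_n| .$$

*(c) At points of $\Omega$ where $|D|\approx m_0$,*
$$|\partial_c^jD^{-1}|\lesssim m_0^{-1}|c|^{-j},\qquad|\partial_c^j\theta|\lesssim|c|^{-j},\qquad\Big|\partial_c^j\Big(\theta'+\frac1{U'(0)D^2}\Big)\Big|\lesssim|c|^{\kappa-1-j}.$$

*Proof.* **An expansion.** Write $\gamma=\gamma(0)$ and $\lambda=\log(-c)$, with $|\operatorname{Im}\lambda|<\pi$. Let $\phi$ be $\phi_+$ or $\chi$. Let $\alpha=(\alpha_1,\alpha_2)$ be the value of its $\tilde Z$ at $y=0$, $c=0$. Then $\alpha$ is real and $|\alpha|\approx1$.

We have $|A_c-A_0|\lesssim|c|$ and $\Lambda(s)^2\log(es)\lesssim s^\sigma$. Duhamel's formula therefore gives $|\zeta^{\pm A_c}-\zeta^{\pm A_0}|\lesssim|c||\zeta|^{-\sigma}$ for bounded $\zeta$. Where $U\ge2|c|$, we also have $w^{\pm A_c}=U^{\pm A_c}(I+O(|c|/U))$, and hence $|\mathcal E_c-\mathcal E_0|\lesssim|c|U^{-1-\sigma}$. Where $U\le2|c|$, we use the bound in (3.2). It follows that
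$$\int_0^{U(s_+)}|\mathcal E_c-\mathcal E_0|\,dU\lesssim|c|^{1-\sigma}.$$
The data at $s_+$ change by $O(|c|)$. Therefore
$$\phi(0,c)=(-c)^{1/2}\Big(\alpha_1\cosh\gamma\lambda+\alpha_2\frac{\sinh\gamma\lambda}\gamma\Big)+\mathcal R(c),\qquad|\mathcal R|\lesssim m_0|c|^{1-\sigma}.\tag{3.5}$$
By (3.3), $|\mathcal R^{(j)}|\lesssim m_0|c|^{-j}$ for every $j$. Since $\kappa<1-\sigma$, the Landau–Kolmogorov interpolation inequality on the segment $[c/2,c]$ gives
$$|\mathcal R^{(j)}|\lesssim m_0|c|^{\kappa-j}.\tag{3.6}$$

**(a)** Take $\phi=\phi_+$, and suppose first that $J(0)\le1/4$. Then
$$\lim_{y\to0}\frac{|\phi_+(y,0)|}{U^{1/2}\Lambda_0(1/U)}\approx|\alpha_2-\gamma\alpha_1| .$$
By (S3), this is nonzero for each $k$. As $k\to\infty$, every subsequential limit of $\phi_+(\cdot,0)$ is a nonzero multiple of $y^{1/2}K_\gamma(y)$, which is $\approx y^{1/2}\Lambda_0(1/y)$ near $0$. The vectors $\alpha$ converge along such a subsequence, by (3.2). Hence $\inf_k|\alpha_2-\gamma\alpha_1|>0$, and (3.5) gives $|D|\approx m_0$.

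Now suppose $\gamma=i\nu$ with $\nu>0$. Then (3.5) reads
$$(-c)^{-1/2}D=\alpha_0\cos(\nu\lambda+\vartheta)+O(|c|^\kappa),\qquad\alpha_0\approx1,\quad\vartheta\in\mathbb R .$$
By Rouché's theorem, for small $|c|$ there is exactly one zero near each zero of the cosine, and there are no others. The $\lambda$-derivative at these zeros has size $\approx1$. They are real by (S1).

Choose $\tau\in[1,e^{\pi/\nu}]$ with $|\cos(\nu\log(\tau/t)+\vartheta)|=1$. We use
$$|\cos(\nu\lambda+\vartheta)|^2=\cos^2(\nu\operatorname{Re}\lambda+\vartheta)+\sinh^2(\nu\operatorname{Im}\lambda).$$
On the stated curve the first term is bounded below when $|\operatorname{Im}\lambda|$ is small. The second is bounded below otherwise.

**(b)** There is no eigenvalue $c\le-R$, because then $Q>0$. For $|c_n|\le\delta_0$, the count and the size of $D'$ were just obtained.

For $c_n\le-\delta_0$, put $\xi=\phi_+/w$, so that $(w^2\xi')'=(w^2-N^2)\xi$. Differentiate in $c$, multiply by $\xi$ and integrate. This gives
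$$\partial_y\phi_+(0,c_n)\,D'(c_n)=-2\int_0^kw(\xi'^2+\xi^2)\,dy .$$
The integral is $\gtrsim1$, since $w$ and $|Y_{\phi_+}|$ are $\approx1$ on $[0,s_+]$. So $|D'(c_n)|\approx1$. As $D''$ is bounded in this range, these zeros are uniformly separated.

In all cases $\Lambda_0(1/|c_n|)\approx1$. The identity $\chi(0)\,\partial_y\phi_+(0)=1$ at $c_n$, together with (3.3), gives $|\chi(0,c_n)|\approx|c_n|^{1/2}$. This yields the size of the residue.

**(c)** The first two bounds follow from (3.3). For the third, write
$$\theta'=-D^{-2}(\phi_+\partial_c\chi-\chi\,\partial_c\phi_+)|_{y=0}.$$
The main terms in (3.5) contribute exactly $\det(\alpha^\chi,\alpha^{\phi_+})$ to the bracket. Since $\det w^{A_0}=1$, this determinant equals $W(\chi,\phi_+)/U'(0)=1/U'(0)$. The other terms are controlled by (3.6). $\square$

## 4. The Green's function

Fix $\delta=\delta_0/2$ in the definition of the interior zone. The Dirichlet Green's function of $\partial_y^2-Q$ is symmetric, and
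$$G(y,z)=\phi_-(y)\phi_+(z)/W(\phi_-,\phi_+)\qquad(y\le z).$$
In the interior zone put $G^\circ=G$. In the wall zone put $G^\circ(y,z)=\chi(\min(y,z))\,\phi_+(\max(y,z))$. Since $\chi+\theta\phi_+$ vanishes at $0$, in the wall zone we have
$$G(y,z)=G^\circ(y,z)+\theta(c)\,\phi_+(y)\phi_+(z).\tag{4.1}$$

**Lemma 5.** *Let $\ell=\min(|w_y|,|w_z|)$. In both zones, for $y\ne z$, $a,a'\in\{0,1\}$ and $j\ge0$,*
$$|\partial_c^j\partial_y^a\partial_z^{a'}G^\circ|\lesssim m_ym_z\,r_y^{-a}r_z^{-a'}\,\ell^{-j}e^{-|y-z|/4}.$$

*Proof.* Let $y<z$. If $\operatorname{Re}w_y\le8R$ and $\operatorname{Re}w_z\ge-8R$, multiply the bounds (3.3), using Lemma 3 in the interior zone. When $\ell>1$, the exponentials supply the factor $\ell^{-j}$.

Suppose $\operatorname{Re}w_y>8R$. The remaining case is symmetric. Choose $s>s_+$ with $\operatorname{Re}w_s=\frac12\operatorname{Re}w_y$. Then
$$G^\circ=\chi_s(y)\phi_+(z)+(\theta_1+\theta_2)\phi_+(y)\phi_+(z).$$
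Here $\theta_2=q_\chi(s)/q_+(s)$. In the wall zone $\theta_1=0$. In the interior zone $\theta_1=q_-(s_+)/W(\phi_-,\phi_+)$, which is bounded with all its $c$-derivatives.

By Lemma 2, the first term is holomorphic and $O(e^{-(z-y)/2})$ on a $c$-disc of radius $\frac14\operatorname{Re}w_y\approx\ell$. The products $\phi_+(y)\phi_+(z)$ and $\theta_2\phi_+(y)\phi_+(z)$ are holomorphic and $O(e^{-(z-y)/2-(y-s)})$ on a disc of radius $1/2$. The same bounds hold after applying $\partial_y^a\partial_z^{a'}$. Since $y-s\gtrsim\ell$, Cauchy's estimate finishes the proof. $\square$

## 5. Proof of Theorem B

### 5.1 Two formulas for the resolvent

Put $f=\omega^0-U''\rho^0$. The stream function and density of $(\mathcal L-c)^{-1}u^0$ are $\Phi-\rho^0$ and $\Phi/w$, where
$$\Phi''-Q\Phi=f/w+(\rho^0)''-\rho^0,\qquad\Phi=\rho^0\text{ on the walls}.$$
Let $P(y)=-\partial_zG(y,0)$, which equals $\phi_+(y)/D$ in the wall zone. Then
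$$\Phi(y)=\int_0^k\Big(\frac{Gf}{w_z}-\partial_zG\,(\rho^0)'-G\rho^0\Big)dz+\rho^0(k)\,\partial_zG(y,k)+\rho^0(0)P(y).\tag{5.1}$$

If $\|u^0\|_2<\infty$, put $h=f/N^2$. As in [1], we subtract $wh$:
$$(\partial_y^2-Q)(\Phi-wh)=(\rho^0)''-\rho^0-U'h'+wh-(wh')' .$$
This gives
$$\Phi=wh+\mathcal B_c[G(y,\cdot)]+(\rho^0(0)+c\,h(0))P,\tag{5.2}$$
where
$$\mathcal B_c[g]=\int_0^k\Big(g\big((\rho^0)''-\rho^0-U'h'\big)+w(gh+g'h')\Big)dz+(\rho^0-wh)(k)\,g'(k).$$

Define $H_0=\mathcal B_0[\phi_+(\cdot,0)]$, and define $H_k$ by reflection. By (3.3), $|H_0|\lesssim\|u^0\|_2$. If $\rho^0(0)=0$, integrate by parts and use (2.5). The terms at $k$ cancel and those at $0$ vanish, leaving
$$H_0=\int_0^k\phi_+(z,0)\Big(\frac{\omega^0}U-\frac{N^2\rho^0}{U^2}\Big)dz ,$$
as claimed in Section 2.

### 5.2 The contour

For $t\ge t_0$, with $t_0$ large, let $\Gamma$ be the boundary of the rectangle
$$[-\tau/t,\;V+\tau'/t]\times[-1/t,\;1/t].$$
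The numbers $\tau,\tau'$ come from Lemma 4(a) at the two walls, and equal $1$ at a wall where $J\le1/4$. Each point in the left half of $\Gamma$ lies in the interior zone, or lies in $\Omega$ and satisfies $|D|\approx m_0$.

The operator $\mathcal L$ is bounded on $L^2\times H^1$, so Dunford's formula gives
$$(\psi^{\rm d},\rho^{\rm d})(t)=-\frac1{2\pi i}\oint_\Gamma e^{-ict}\Big(\Phi,\frac\Phi w\Big)dc-\big(\text{the modes with }c_n\text{ inside }\Gamma\big).\tag{5.3}$$
We estimate the integral in §§5.3–5.4 and the modes in §5.5.

For $F$ holomorphic near $\Gamma$, integration by parts gives
$$\Big|\oint_\Gamma e^{-ict}F\,dc\Big|\lesssim t^{-j}\oint_\Gamma|\partial_c^jF|\,|dc| .\tag{5.4}$$
By symmetry we estimate the right side only on the left half of $\Gamma$, where $r_k\approx1$. Put
$$d=\min(|w_y|,|w_z|,|c|).$$
On $\Gamma$ we have $d\ge1/t$, and $\oint_\Gamma d^{-j}|dc|\lesssim t^{j-1}$ for $j\ge2$.

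Let $\mathcal D_y$ denote any of $1$, $\partial_y$, $1/w_y$. Applying $\partial_y$ to (5.1) or (5.2) also produces a term from the jump of $\partial_zG$ at $z=y$. That term is affine in $c$, so it disappears in (5.4) when $j\ge2$.

### 5.3 The integral in (2.2)

Use (5.1) and $j=2$. By Lemma 5, (4.1), (3.3) and Lemma 4(c),
$$|\partial_c^2\mathcal D_y\mathcal D_zG|\lesssim\mathfrak n(|w_y|)\,\mathfrak n(|w_z|)\,d^{-2}e^{-|y-z|/4}.$$
The smaller of $|w_y|,|w_z|$ is at least $1/t$, and the larger is at least $|y-z|/2$. The integral terms in (5.1) therefore contribute operators with kernels bounded by
$$C\,t^{-1/2}\Lambda(t)\,\mathfrak n(|y-z|)\,e^{-|y-z|/4}.$$
By Young's inequality their norms on $L^2$ are $O(t^{-1/2}\Lambda(t))$. The same estimate with $r_z\approx1$ handles $\partial_zG(y,k)$, and it handles $P$ in the interior zone.

On $\Gamma\cap\Omega$,
$$|\partial_c^2\mathcal D_yP|\lesssim\frac{m_y}{r_ym_0}\min(r_y,|c|)^{-2}e^{-y/2}.$$
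Put $\hat y=\min(1,y+1/t)$ and split into two parts.

*Where $|c|\le r_y$.* Here $r_y\gtrsim\hat y$, and (2.6) gives $\Lambda_y(1/r_y)\lesssim\Lambda_0(1/|c|)$. This part contributes $O((t\hat y)^{-1/2}e^{-y/2})$, which has $L^2$ norm $O(t^{-1/2}\sqrt{\log t})$.

*Where $r_y<|c|$.* Here $|c|\gtrsim\hat y$ and $y\le2\delta_0$. This part contributes
$$O\big((t\hat y)^{-1/2}\Lambda_y(t)/\Lambda_0(1/\hat y)\big).$$
If $J(0)\le1/4$, then $\int_0^1y^{-1}\Lambda_0(1/y)^{-2}dy<\infty$, and the $L^2$ norm is $O(t^{-1/2}\Lambda(t))$. If $J(0)>1/4$, then $\Lambda_y\lesssim1$ for $y\le2\delta_0$ once $\delta_0$ is small, and the norm is $O(t^{-1/2}\sqrt{\log t})$.

Since $P$ is multiplied by $\rho^0(0)$, the integral in (5.3) obeys (2.2).

### 5.4 The integral in (2.3) and (2.4)

Use (5.2) and $j=3$. Call a kernel $K(y,z,c)$ *regular* if
$$|\partial_c^jK|\lesssim\mathfrak n(d)\,d^{1-j}e^{-|y-z|/8}\qquad(j=1,2,3).$$
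A regular kernel contributes $O(t^{-3/2}\Lambda(t)e^{-|y-z|/8})$ to (5.4).

Let $\mathcal Tg$ denote any of $g(z)$, $w_zg(z)$, $w_zg'(z)$ and $g'(k)$, with $z=k$ in the last case. The functional $\mathcal B_c$ integrates these against $L^2$ functions, or evaluates them at $z=k$, with coefficients of size $O(\|u^0\|_2)$.

Since $1+|w_z|\lesssim(1+\ell)(1+|y-z|)$, Lemma 5 gives
$$|\partial_c^j\mathcal TG^\circ|\lesssim m_ym_z(1+|w_z|)\,\ell^{-j}e^{-|y-z|/4}\lesssim\mathfrak n(\ell)\,\ell^{1-j}e^{-|y-z|/8}.$$
So $\mathcal TG^\circ$ is regular. Taking $z=0$ shows in the same way that $P$ and $cP$ are regular in the interior zone. On $\Gamma\cap\Omega$, the kernel $cP$ is still regular, because $|\partial_c^j(cP)|\lesssim|c|^{1/2}m_yd^{-j}e^{-y/2}$.

For the rank-one term in (4.1), put $X(c)=\phi_+(y,c)\,\mathcal T\phi_+(z,c)$. By (3.3),
$$|\partial_c^jX|\lesssim\mathfrak n(\ell)\,\ell^{1-j}e^{-(y+z)/8}\qquad(j\ge0).$$
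We claim that
$$|X(c)-X(0)|\lesssim|c|\,\mathfrak n(|c|)\,e^{-(y+z)/8}.\tag{5.5}$$
If $\min(U(y),U(z))\le2|c|$, each of the two terms obeys this bound. Otherwise $\ell\ge|c|$ along the segment $[0,c]$, and we integrate $\partial_cX$.

By (5.5), Lemma 4(c) and the Leibniz rule, $\theta(c)(X(c)-X(0))$ is regular. Thus, at points of $\Omega$ where $|D|\approx m_0$,
$$\Phi=wh+(\text{regular terms})+H_0\,\theta(c)\,\phi_+(y,0)+\rho^0(0)\frac{\phi_+(y,c)}{D(c)} .\tag{5.6}$$

By Lemma 4(c), $|\theta'''|\lesssim|c|^{-3}(\Lambda_0(1/|c|)^{-2}+|c|^\kappa)$. Using (2.6), the $H_0$ term therefore contributes at most
$$C|H_0|\big(t^{-1}\Lambda_0(t)^{-2}+t^{-1-\kappa}\big)$$
in $L^2$. Here $t^{-1-\kappa}\lesssim t^{-3/2}\Lambda(t)$, by the choice of $\kappa$.

For the last term, $m_0^{-1}\lesssim t^{1/2}/\Lambda_0(t)$ on $\Gamma$. Hence
$$|\partial_c^3(\phi_+/D)|\lesssim t^{1/2}\Lambda_0(t)^{-1}\min(r_y,|c|)^{-3}e^{-y/2},$$
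and this term contributes $O(|\rho^0(0)|\,t^{-1/2}/\Lambda_0(t))$. So the integral in (5.3) obeys (2.3).

For (2.4), Lemma 5 and (4.1) give
$$|\partial_c^3\mathcal D_y\mathcal TG|\lesssim\frac{m_y}{r_y}(d^{-2}+d^{-3})e^{-|y-z|/8},$$
and $m_y/r_y\lesssim t^{1/2}\Lambda_y(t)$ on $\Gamma$. When $\rho^0(0)=0$, this covers every kernel in (5.2), since $cP=w_z\partial_zG|_{z=0}$. So the integral also obeys (2.4).

### 5.5 The modes, and parts 1–5

At an eigenvalue $c_n<0$, the resolvent has a simple pole, and the residue of $\Phi$ is $a_n\phi_+(\cdot,c_n)$ for a scalar $a_n$. So $c_n$ is simple, and $\Pi_nu^0$ has $(\psi,\rho)=-a_n(\phi_+,\phi_+/w)$.

At $c=c_n$ we have $\Lambda_y(1/r_y)\lesssim1$, by (2.6) and Lemma 4(a). Hence
$$|\phi_+|\lesssim e^{-y/2},\qquad|\phi_+'|+|\phi_+/w|\lesssim\min(1,y+|c_n|)^{-1/2}e^{-y/2}.$$
The last function has $L^2$ norm $O(L_n)$, where $L_n=\log^{1/2}(2+1/|c_n|)$.

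Taking residues in (5.1) and using Lemma 4(b) gives
$$a_n=\frac{\rho^0(0)}{D'(c_n)}+O\big(|c_n|L_n\|u^0\|_1\big).\tag{5.7}$$
Taking residues in (5.2) and using (5.5) gives
$$a_n=\frac{\rho^0(0)}{D'(c_n)}+H_0\operatorname{Res}_{c_n}\theta+O\big(|c_n|^{3/2}\Lambda(1/|c_n|)\|u^0\|_2\big).\tag{5.8}$$
(For $|c_n|>\delta_0$, (5.8) follows directly from (5.7).) There are $O(1)$ eigenvalues in each dyadic interval, so (5.7) proves (2.1).

Negative eigenvalues inside $\Gamma$ occur only when $J(0)>1/4$, and then $\Lambda_0\approx1$. They satisfy $|c_n|\lesssim1/t$. Summing (5.7) and (5.8) over them gives the following bounds for their total contribution:

* in $\|\cdot\|_E$, at most $C|\rho^0(0)|\,t^{-1/2}\sqrt{\log t}+Ct^{-1}\log t\,\|u^0\|_1$;
* for $\psi$ in $L^2$, at most $C|\rho^0(0)|\,t^{-1/2}+C|H_0|\,t^{-1}+Ct^{-3/2}\Lambda(t)\|u^0\|_2$;
* pointwise, when $\rho^0(0)=0$, at most $C\sum|c_n|^{1/2}\|u^0\|_2\lesssim t^{-1/2}\|u^0\|_2$.

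This proves (2.2)–(2.4) for $t\ge t_0$.

For $t\le t_0$, the same sums over all $n$ bound the wave part. The full solution is bounded in $L^2\times L^2$, because $\mathcal L-U$ is uniformly bounded on that space. This bounds $\psi$ in $H^2$, and integrating $(\partial_t+iU)\rho=i\psi$ bounds $\rho$ pointwise. Together with Lemma 4, this proves parts 1–4.

For part 5, let $J(0)>1/4$ and suppose that every $a_n$ vanishes. Multiply (5.7) by $D'(c_n)$ and let $c_n\to0$. This gives $\rho^0(0)=0$. Then divide (5.8) by $|c_n|$ and let $c_n\to0$. This gives $H_0=0$.

### 5.6 Part 6

Let $J(0)\le1/4$. Fix a mode $k$ with $\rho^0(0)\ne0$ if there is one, and otherwise a mode with $H_0\ne0$. Constants may now depend on $k$ and the data.

For $\operatorname{Im}c>0$, the transform $i\int_0^\infty e^{ict}\psi^{\rm d}\,dt$ differs from $\Phi(c)$ by a function holomorphic near $0$. This follows from (2.1) and the absence of eigenvalues near $0$. Formula (5.6) holds on all of $\Omega$. Take $c=i\eta$ with $\eta\downarrow0$, and suppose that $\|\psi^{\rm d}(t)\|_{L^2}=o(E_0(t))$.

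If $\rho^0(0)\ne0$, all terms in (5.6) but the last are bounded. So $\|\Phi(i\eta)\|_{L^2}\gtrsim m_0^{-1}\to\infty$. But the assumed decay gives
$$\|\Phi(i\eta)\|_{L^2}=O(1)+o\Big(\int_1^\infty e^{-\eta t}E_0(t)\,dt\Big)=o(m_0^{-1}),$$
a contradiction.

If $\rho^0(0)=0$ and $H_0\ne0$, then (5.6) and Lemma 4(c) give
$$\|\partial_c\Phi(i\eta)\|_{L^2}\ge C^{-1}m_0^{-2}-C\,\mathfrak n(\eta).$$
The hypothesis of part 6 says that $\mathfrak n(\eta)=o(m_0^{-2})$. But the assumed decay gives
$$\|\partial_c\Phi(i\eta)\|_{L^2}=O(1)+o\Big(\int_1^\infty te^{-\eta t}E_0(t)\,dt\Big)=o(m_0^{-2}),$$
again a contradiction. This completes the proof of Theorem B. $\square$

## 6. Proof of Theorem A

**The case $J>1/4$.** Multiply (3.1) by $\bar g$, integrate, and take imaginary parts. For a solution vanishing on both walls this gives Howard's identity
$$\operatorname{Im}c\int_0^k\Big(|g'|^2+|g|^2+\frac{U'^2(J-\frac14)}{|w|^2}|g|^2\Big)dy=0,$$
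which proves (S1).

Now take a nonzero solution at $c+i0$, and write $\gamma(y_c)=i\nu$. By (3.2), near the critical point
$$\phi=w^{1/2}\big(aw^{i\nu}+a'w^{-i\nu}+o(1)\big),\qquad(a,a')\ne(0,0).$$
Suppose $\phi$ vanishes on both walls. Then on each side of $y_c$ it is a constant multiple of a real function. On the right this forces $|a|=|a'|$. On the left, where $\arg w=-\pi$, it forces $|a|e^{\pi\nu}=|a'|e^{-\pi\nu}$. These are incompatible, so (S2) holds. Condition (S3) is vacuous.

**Couette flow with $\beta^2\le1/4$.** Here $0\le\gamma<1/2$. Let $c\notin[0,k]$, and let $\phi$ vanish on both walls. Then $g=w^{\gamma-1/2}\phi$ solves $(w^{1-2\gamma}g')'=w^{1-2\gamma}g$, so
$$\int_0^kw^{1-2\gamma}(|g'|^2+|g|^2)\,dy=0 .$$
The argument of $w$ varies by less than $\pi$, so the values of $w^{1-2\gamma}$ lie in an open half-plane bounded by a line through $0$. Hence $g=0$. This excludes all eigenvalues off $[0,k]$ and proves (S1).

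For $0<c<k$, use the basis $w^{1/2}I_\gamma(w)$, $w^{1/2}K_\gamma(w)$. The Dirichlet determinant at $c+i0$ is a nonzero multiple of
$$I_\gamma(k-c)K_\gamma(e^{-i\pi}c)-K_\gamma(k-c)I_\gamma(e^{-i\pi}c).$$
By (3.4) and $I_\gamma(e^{-i\pi}c)=e^{-i\pi\gamma}I_\gamma(c)$, its imaginary part is
$$\sin(\pi\gamma)\big(I_\gamma(k-c)K_\gamma(c)+K_\gamma(k-c)I_\gamma(c)\big)+\pi I_\gamma(k-c)I_\gamma(c)>0 .$$
This proves (S2).

Finally, the solution for $c=0$ that vanishes at $k$ is $y^{1/2}\big(I_\gamma(k)K_\gamma(y)-K_\gamma(k)I_\gamma(y)\big)$. Since $I_\gamma(k)>0$, (S3) holds. $\square$

## 7. Optimality of the rates and the regularity

**Proposition 6.** *Assume (S) and let $s\in\mathbb R$. For data in $C_c^\infty(0,k)$, let $\|u^0\|_s$ be the norm of $H^{s-1}(\mathbb R)\times H^s(\mathbb R)$. Suppose that (2.2), respectively (2.3), holds for all $k$ and all such data with its first term replaced by $a(t)\|u^0\|_s$. Then for large $t$*
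$$a(t)\gtrsim t^{-1/2}\Lambda(t)\max(1,t^{1-s}),\qquad\text{respectively}\qquad a(t)\gtrsim t^{-3/2}\Lambda(t)\max(1,t^{2-s}).$$

*Proof.* Translate fixed data to points $y_k$ whose distance from both walls tends to infinity. Choose them so that $y_k/k$ tends to a minimum point of $J$. By the exponential decay in (3.3) and §5.5, the wave part and the numbers $H_b$ tend to $0$.

After translation and removal of a constant phase, $e^{-itU}$ and the uniformly bounded operators $\mathcal L-U$ converge strongly. For fixed $t$, Duhamel's formula then shows that the solutions converge to the solution on $\mathbb R$ with constant $U'$ and $N^2$, and with $J=\min J$. The assumed bound passes to this limit, and it extends to Schwartz data by density.

On $\mathbb R$, take the Fourier transform in $y$, as in [3]. Along $\xi=\eta-U't$,
$$\frac{d^2\hat\omega}{d\xi^2}=-\frac{J\hat\omega}{1+\xi^2},\qquad\hat\rho=\frac{U'}{iN^2}\frac{d\hat\omega}{d\xi},\qquad\hat\psi=-\frac{\hat\omega}{1+\xi^2}.$$
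Let $F(\xi)$ be the fundamental matrix for $(\hat\omega,\hat\rho)$ with $F(0)=I$. Then $\det F=1$. Infinity is a regular singular point with exponents $\frac12\pm\gamma$. So, as $|\xi|\to\infty$, the two rows of $F$ have sizes $\approx|\xi|^{1/2}\Lambda(|\xi|)$ and $\approx|\xi|^{-1/2}\Lambda(|\xi|)$.

Data concentrated at $\eta=0$ therefore give $a(t)\gtrsim t^{-1/2}\Lambda(t)$, respectively $a(t)\gtrsim t^{-3/2}\Lambda(t)$.

Next take $(\hat\omega,\hat\rho)=(0,1)$ concentrated at $\eta=U't+\xi_0$, where $\xi_0\in[0,1]$. After $L^2$ normalization, these data have $\|u^0\|_s\approx t^s$. At time $t$ the solution is concentrated at frequency $\xi_0$, with amplitude
$$F(\xi_0)\big(-F_{12}(\eta),F_{11}(\eta)\big)^{\mathsf T}.$$
The vector $(-F_{12},F_{11})(\eta)$ has size $\approx t^{1/2}\Lambda(t)$, and it changes by only $O(t^{-1/2}\Lambda(t))$ as $\xi_0$ varies. No nonzero solution has $\hat\omega\equiv0$ on $[0,1]$. Hence some $\xi_0$ gives $|\hat\psi|\gtrsim t^{1/2}\Lambda(t)$. In both cases $a(t)\gtrsim t^{1/2-s}\Lambda(t)$, which is the remaining bound. $\square$
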